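\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem*{note}{Note}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\exc}{\quad\Vert}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{The second main theorem on irregular surfaces}
\author{Claude}
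\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the second main theorem conjectured by Griffiths, with Vojta's truncation at
level one, for entire curves on smooth projective surfaces of positive irregularity.
The new case is that of a surface fibered over an elliptic curve, where the inequality
holds outside finitely many algebraic curves. The main step is a rigidity theorem for
translation-invariant measures on the space of meromorphic functions.
\end{abstract}
\maketitle

\section{Overview of the paper}

\subsection{Introduction}

Let $S$ be a smooth complex projective variety, $D$ a simple normal crossing divisor,
and $A$ an ample line bundle. For an entire curve $\varphi\colon\CC\to S$, we write
$T(r,A)$ for the characteristic function, and $\bar N(r,D)$ for the counting function
of the set $\varphi^{-1}(D)$, without multiplicities. The central conjecture of value
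distribution theory, due to Griffiths \cite{Gri} and in this truncated form to Vojta
\cite{Voj}, predicts that
\begin{equation}\label{eq:SMT}
	T(r,K_S+D)\le \bar N(r,D)+\varepsilon\,T(r,A)\exc
\end{equation}
for every $\varepsilon>0$, provided that $\varphi$ has Zariski dense image. The symbol
$\Vert$ means that a set of radii of finite measure is excluded.

In dimension one, \eqref{eq:SMT} is the theorem of Nevanlinna and Ahlfors. Yamanoi
proved it whenever the Albanese map of $S$ is generically finite onto its image
\cite{Y2,Y3}. Among irregular surfaces, this leaves those whose Albanese image is a
curve. If that curve has genus at least two, no entire curve is Zariski dense.

\begin{question}
Does \eqref{eq:SMT} hold on a surface that is fibered over an elliptic curve?
\end{question}

We show that it does, with no assumption on the fibers, the divisor, or the growth of
the entire curve.

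\begin{note}
The following results are the closest to ours.
\begin{enumerate}
\item For any family of curves $f\colon S\to E$, Yamanoi \cite{Y1} proved
\eqref{eq:SMT} with an additional error term $C_\varepsilon T(r,f\circ\varphi)$. This
answers the question when $f\circ\varphi$ is small compared to $\varphi$. Our task is
to remove the error term, and we use the local form of his theorem to do so.
\item For curves in semi-abelian varieties, the truncated second main theorem is due
to Noguchi, Winkelmann, and Yamanoi \cite{NWY}.
\item When $D=0$ and $K_S$ is big, \eqref{eq:SMT} says that no entire curve is Zariski
dense. The recent preprint \cite{EC} proves the Green--Griffiths--Lang conjecture for
all surfaces of general type. We do not use it. The inequality also has content on
ruled and elliptic surfaces, which can carry Zariski dense entire curves.
\end{enumerate}
\end{note}

\subsection{Results about surfaces}

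The theorems in this section are proved in \S\ref{subsec:surfaces}. Throughout, $S$ is
a smooth projective surface, and $D$ and $A$ are as above.

\begin{theorem}\label{thm:main}
Suppose that $S$ maps onto an elliptic curve. For every $\varepsilon>0$, there is a
proper algebraic subset $Z_\varepsilon\subset S$ such that \eqref{eq:SMT} holds for
every nonconstant entire curve whose image is not contained in $Z_\varepsilon$.
\end{theorem}

\begin{corollary}\label{cor:irregular}
If $H^0(S,\Omega_S^1)\ne0$, then \eqref{eq:SMT} holds for every Zariski dense entire
curve in $S$.
\end{corollary}

\begin{note}
The exceptional set has to depend on $\varepsilon$. Take a relatively minimal elliptic
surface over an elliptic curve, with $\chi(\mathcal O_S)>0$ and infinitely many
sections. Each section $C$ has $K_S\cdot C=\chi(\mathcal O_S)$, and so violates
\eqref{eq:SMT}, with $D=0$, once $\varepsilon$ is small.
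\end{note}

The same proof applies to algebraic curves. Here we fall short of Vojta's conjecture,
which predicts that one can take $C=1$ below.

\begin{theorem}\label{thm:algebraic}
In Theorem~\ref{thm:main}, one can choose $Z_\varepsilon$ and a constant $C$ so that
\[
	\deg\varphi^*(K_S+D)\le\#\varphi^{-1}(D)+\varepsilon\deg\varphi^*A
	+C\max(0,2\gamma-2)
\]
for every nonconstant morphism $\varphi\colon Y\to S$ from a smooth projective curve
of genus $\gamma$ with $\varphi(Y)\not\subset Z_\varepsilon$.
\end{theorem}

\subsection{Results about moving targets}

Both theorems come from a statement about meromorphic functions. Let $E=\CC/\Lambda$
be an elliptic curve. Let $\omega_E$ and $\FS$ be the flat form on $E$ and the
Fubini--Study form on $\PP^1$, both of mass one. We write $[x,y]\le1$ for the chordal
distance on $\PP^1$.

\begin{definition}
A \emph{system of targets} $\ba=(\Gamma,\Sigma)$ consists of a reduced curve
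$\Gamma\subset\PP^1\times E$, finite over $E$ and containing $\{0,1,\infty\}\times E$,
and a nonempty finite set $\Sigma\subset E$ outside of which $\Gamma\to E$ is \'etale.
We denote the branches of $\Gamma$ by $a_1(w),\dotsc,a_q(w)$.
\end{definition}

By a \emph{curve} we shall mean a holomorphic map $\varphi=(x,g)\colon
Y\to\PP^1\times E$ from a connected Riemann surface, with $g$ nonconstant. It is
\emph{admissible} if $\varphi(Y)\not\subset\Gamma$. In that case we put
\[
	k(z)=\max_i\ord_z[x,a_i\circ g],\qquad
	k_1(z)=\begin{cases}k(z)&\text{if }g(z)\in\Sigma,\\
	\max(k(z)-1,0)&\text{otherwise.}\end{cases}
\]
Over $\Sigma$, the orders are those of Puiseux series. Let $n_1(\varphi)=\sum
k_1(z)\delta_z$. When $Y=\CC$, we let $N_1(r,\ba)$ be its counting function, and we
set
\[
	m(r,\ba)=\int_{|z|=r}\max_i\log\frac1{[x,a_i\circ g]}\,\frac{d\theta}{2\pi}.
\]
The next result is a second main theorem in which the targets need not be small.

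\begin{theorem}\label{thm:targets}
Given $\ba$ and $\varepsilon>0$, there are an algebraic curve $\Gamma'\supset\Gamma$
and a constant $C$ such that every curve $\varphi=(x,g)$ not contained in $\Gamma'$
satisfies the following.
\begin{enumerate}
\item[(a)] If $Y=\CC$, then
$m(r,\ba)+N_1(r,\ba)\le(2+\varepsilon)T(r,x)+\varepsilon T(r,g)\exc$.
\item[(b)] If $Y$ is compact of genus $\gamma$, then
$n_1(\varphi)(Y)\le(2+\varepsilon)\deg x+\varepsilon\deg g+C(2\gamma-2)$.
\end{enumerate}
\end{theorem}

Here is the idea of the proof. A curve defined on a domain in $\CC$ is called a
\emph{section} if $g$ is the projection to $E$; it is then just a holomorphic map
$\sigma$ to $\PP^1$. By Ahlfors' theory, an entire curve is made up mostly of sections
over large parallelograms. Averaging their translates produces a $\Lambda$-invariant
probability measure on the space $\cS$ of all holomorphic maps $\CC\to\PP^1$. We write
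$\langle\,\cdot\,\rangle$ for the expected mass of a measure in one period
parallelogram.

\begin{theorem}\label{thm:gap}
Let $P$ be an ergodic $\Lambda$-invariant probability measure on $\cS$, carried by
admissible sections, with $\langle\sigma^*\FS\rangle<\infty$. If $\langle
n_1(\sigma)\rangle>2\langle\sigma^*\FS\rangle$, then $P$ is carried by a finite
$\Lambda$-orbit.
\end{theorem}

A section with finite orbit, which we call \emph{periodic}, is an elliptic function,
and so defines an algebraic curve in $\PP^1\times E$. We obtain $\Gamma'$ by adding
finitely many of these to $\Gamma$.

Theorem~\ref{thm:gap} holds because two nearby sections would have to meet too often.
This is a local version of Mumford's gap principle \cite{Mum}. The passage to rescaled
potentials in its proof follows the method of Eremenko and Sodin \cite{ES}. Treating a
space of entire curves as a dynamical system is an idea of Gromov \cite{Gro}.

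\section{Local estimates}

\subsection{The excess measure}\label{subsec:excess}

We normalize $dd^c$ so that $dd^c\log|z|^2=\delta_0$. For standard facts of Nevanlinna
theory we refer to \cite{NW}. Fix a system of targets, and define
\[
	H(x,w)=\sum_{i<j}\frac{[a_i,a_j]^2}{[x,a_i]^2[x,a_j]^2}.
\]
By the triangle inequality, each term is at most $4/\min_i[x,a_i]^2$. On the other
hand, the target nearest to $x$ has distance at least $1/2$ from $0$ or from $\infty$.
Hence
\begin{equation}\label{eq:H}
	\log H=2\max_i\log\frac1{[x,a_i]}+O(1).
\end{equation}

Let $\overline U\to\overline M_{0,q}$ be the universal stable curve, with its divisor
$\mathcal D$ of marked points. The relative forms
$\alpha_{ij}=\dlog\frac{x-a_i}{x-a_j}$ generate the line bundle
$K_q=\omega_{\overline U/\overline M_{0,q}}(\mathcal D)$ \cite{Kap}. They therefore
define a smooth metric on $K_q$, with curvature form $\kappa\ge0$. Their residues
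along $\mathcal D$ are constant, so $\kappa$ restricts to zero on $\mathcal D$.

Let $B\to E$ be the smallest Galois cover on which all the $a_i$ are single-valued,
and let $\cX\subset B\times\overline U$ be the induced family of stable curves. The
function $x$ extends to a morphism $\cX\to\PP^1$. The form $\kappa$ descends to
$\PP^1\times(E\setminus\Sigma)$, where it restricts to zero on $\Gamma$ and equals
$dd^c\log H-2x^*\FS$ off $\Gamma$. We fix a Galois-invariant K\"ahler form $\omega$ on
$B\times\overline U$, so large that
\[
	\omega\ge\kappa+x^*\FS+\omega_E\quad\text{on }\cX.
\]
It descends as well, and $\ell$ will denote length with respect to it.

A curve $\varphi$ lifts to $\cX$ after a ramified covering of its domain. Thus
$\varphi^*\omega$ is locally integrable, and small circles have small length. Moreover,
$\cX\to\PP^1\times B$ is birational. A large multiple of $x^*\FS+\omega_E$, minus
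$\omega$, is therefore cohomologous to a semipositive form plus an effective divisor
over $\Sigma$. For $Y=\CC$, the first main theorem gives
\begin{equation}\label{eq:heights}
	T(r,\omega)\le C\bigl(T(r,x)+T(r,g)\bigr)+O(1),
\end{equation}
with $C$ independent of $\varphi$. For compact $Y$, the same bound holds for degrees.

\begin{definition}
The \emph{excess} of an admissible curve $\varphi$ is the signed measure
\[
	\mu(\varphi)=dd^c\log H(\varphi)+n_1(\varphi)-2x^*\FS.
\]
\end{definition}

By \eqref{eq:H}, the first term has an atom of mass $-k(z)$ at $z$. Consequently,
\begin{equation}\label{eq:mu}
	\mu(\varphi)=\varphi^*\kappa-\sum_{\varphi(z)\in\Gamma,\ g(z)\notin\Sigma}\delta_z.
\end{equation}

\subsection{Yamanoi's inequality}

A \emph{region} is a relatively compact domain in a Riemann surface, with piecewise
analytic boundary. For a region $R$ with Euler characteristic $e$, put
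$\rho^+(R)=\max(0,-e)$. Fix K\"ahler forms $\omega_U$ on $\overline U$ and $\omega_M$
on $\overline M_{0,q}$. The following is a special case of \cite[Theorem~4]{Y1}; by
Stokes' theorem, the choice of metric on $K_q$ does not matter.

\begin{theorem}[Yamanoi]\label{thm:yamanoi}
For every $\varepsilon>0$ there is a constant $C$ with the following property. Let
$\psi$ be a holomorphic map to $\overline U$, defined near the closure of a region
$R$, whose projection $b$ takes values in $M_{0,q}$. Assume that the cross-ratio of
$\psi$ with any three marked points is nonconstant. Then
\[
	\int_R\psi^*\kappa\le\#\bigl(R\cap\psi^{-1}\mathcal D\bigr)
	+\varepsilon\int_R\psi^*\omega_U
	+C\Bigl(\int_Rb^*\omega_M+\rho^+(R)+\operatorname{length}_{\psi^*\omega_U}\partial R\Bigr).
\]
\end{theorem}

\begin{proposition}\label{prop:Y}
For every $\varepsilon>0$ there is a constant $C$ such that, for every admissible
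curve $\varphi$ and every region $R$ with $g(\partial R)\cap\Sigma=\emptyset$,
\[
	\mu(\varphi)(R)\le\varepsilon\int_R\varphi^*\omega+C\Bigl(\int_Rg^*\omega_E
	+\#\bigl(R\cap g^{-1}\Sigma\bigr)+\rho^+(R)+\ell(\partial R)\Bigr).
\]
\end{proposition}

\begin{proof}
Remove small discs around the points of $g^{-1}\Sigma$. This increases $\rho^+$ by at
most the number of those points, and changes integrals and lengths arbitrarily little.
So we may assume that $g$ avoids $\Sigma$.

Now apply Theorem~\ref{thm:yamanoi} to the components of the unramified cover
$R\times_EB$, and use \eqref{eq:mu}. On $B$, the pullback of $\omega_M$ differs from a
multiple of $\omega_E$ by an exact form. Its integral is thus bounded by a multiple of
$\int_Rg^*\omega_E+\ell(\partial R)$.

If some cross-ratio is constant, first replace $x$ by $x+sh$. Here $h\ne0$ is
holomorphic, vanishes to high order wherever $\varphi$ meets $\Gamma$ on $\overline R$,
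and vanishes at one further point. For small $s\neq0$, the points of intersection with
$\Gamma$ do not change, and all the cross-ratios are nonconstant. Then let $s\to0$.
\end{proof}

On a small disc, a ramified base change removes the contribution of $\Sigma$.

\begin{corollary}\label{cor:disc}
Let $\sigma$ be an admissible section near the closure of a disc $\Delta$ with center
$w_0$ and radius $r$. If $\overline\Delta\setminus\{w_0\}$ contains no point over
$\Sigma$, then
\[
	\mu(\sigma)\bigl(\Delta\setminus\{w_0\}\bigr)\le
	\varepsilon\int_\Delta\sigma^*\omega+C_\varepsilon\bigl(r^2+\ell(\partial\Delta)\bigr).
\]
\end{corollary}

\begin{proof}
Pull the curve back by $w=w_0+z^N$. All areas and lengths are multiplied by $N$, and
so is the excess away from the center. The center contributes a bounded amount to
Proposition~\ref{prop:Y}. Divide by $N$ and let $N\to\infty$.
\end{proof}

\subsection{Semicontinuity}

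We shall use two classical compactness principles. The first is Montel's: a sequence
of holomorphic maps to $\PP^1$ with bounded area has a subsequence that converges,
locally uniformly outside a finite set, to a holomorphic map. The second is the
following.

\begin{lemma}\label{lem:compact}
Let $U_n$ be locally integrable functions on a plane domain, uniformly bounded from
below. Suppose that $dd^cU_n\le\alpha_n$ for positive measures $\alpha_n$ of locally
bounded mass. Then a subsequence either tends to $+\infty$ locally in measure, or
converges in $L^1_{\mathrm{loc}}$. In the second case, the measures $dd^cU_n$ converge
weakly along the subsequence.
\end{lemma}

\begin{proof}
On a relatively compact subdomain, subtract the logarithmic potentials of the
$\alpha_n$. These are bounded above and form a relatively compact set in $L^1$. What
remains is superharmonic and bounded below, so \cite[Theorem~4.1.9]{Hor} applies. The
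last assertion holds because $\alpha_n-dd^cU_n$ is positive.
\end{proof}

Now let $\ba'=(\Gamma',\Sigma')$ be a second system of targets, with
$\Gamma'\supset\Gamma$ and $\Sigma'\supset\Sigma$. Objects attached to it carry a
prime; we arrange that $\omega'\ge\omega$. For a curve not contained in $\Gamma'$, put
\[
	\mu^\sharp(\varphi)=dd^c\log H'(\varphi)+n_1(\varphi)-2x^*\FS.
\]
Since $n_1\le n_1'$, we have
\begin{equation}\label{eq:sharp}
	\mu^\sharp=\mu+dd^c(\log H'-\log H)\qquad\text{and}\qquad\mu^\sharp\le\mu'.
\end{equation}
For a curve contained in $\Gamma'$, we put $\mu^\sharp=0$.

Use a basis of $\Lambda$ to introduce real coordinates $(u,v)$ on $\CC$. Let
\[
	\chi=\max(0,1-|u|)\cdot\max(0,1-|v|),\qquad\Pi=\{|u|<2,\ |v|<2\}.
\]
The translates of $\chi$ by $\Lambda$ form a partition of unity. Given $\eta\ge0$ and
$\delta>0$, we define, for any section $\sigma$ over $\Pi$,
\[
	F(\sigma)=\int\chi\,\bigl(\mu^\sharp(\sigma)-\eta\,\sigma^*\omega\bigr)
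	-\delta\int_\Pi\sigma^*\omega'.
\]

\begin{proposition}\label{prop:F}
The functional $F$ has the following properties.
\begin{enumerate}
\item[(a)] One has $F(\sigma)\le C-\frac\delta2\int_\Pi\sigma^*\omega'$, with $C$
independent of $\sigma$.
\item[(b)] If sections $\sigma_n\not\subset\Gamma'$ converge in measure on $\Pi$ to a
section $\sigma$, then $\limsup F(\sigma_n)\le F(\sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), we may assume that $\sigma\not\subset\Gamma'$. Write
$\sigma^*\omega'=\varrho^2\omega_E$. Apply Proposition~\ref{prop:Y} for $\ba'$ to the
convex regions $\{\chi>s\}$, and integrate over $0<s<1$. By the coarea formula,
\[
	\int\chi\,\mu^\sharp\le\int\chi\,\mu'\le\frac\delta4\int_\Pi\varrho^2\omega_E
	+C\Bigl(1+\int|\nabla\chi|\varrho\,\omega_E\Bigr),
\]
and (a) follows from the Cauchy--Schwarz inequality.

For (b), we may assume by (a) that the areas $\int_\Pi\sigma_n^*\omega'$ are at most
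some constant $M$. Passing to a subsequence, we may also assume that
$\sigma_n\to\sigma$ locally uniformly outside a finite set $\Xi$. We include in $\Xi$
the points of $\Pi$ over $\Sigma'$. The two area terms in $F$ are upper
semicontinuous by Fatou's lemma, so it remains to treat $\int\chi\,\mu^\sharp$.

Suppose first that $\sigma\not\subset\Gamma'$. The measures $dd^c\log H(\sigma_n)$ and
$dd^c\log H'(\sigma_n)$ are at most $3\sigma_n^*\omega'$. By Lemma~\ref{lem:compact},
they converge weakly to the corresponding measures for $\sigma$. In view of
\eqref{eq:sharp}, we have to show that
\begin{equation}\label{eq:usc}
	\limsup\int\chi\,\mu(\sigma_n)\le\int\chi\,\mu(\sigma).
\end{equation}
Add to $\Xi$ the atoms of $\mu(\sigma)$ in the support of $\chi$. On the rest of that
support, $\mu(\sigma_n)\le\sigma_n^*\kappa$, and $\sigma_n^*\kappa$ converges locally
uniformly to $\sigma^*\kappa=\mu(\sigma)$.

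Now let $w_0\in\Xi$. If $\mu(\sigma)$ has no atom at $w_0$, put $w_n=w_0$. If it has
one, then $\sigma$ meets $\Gamma$ at $w_0$, which does not lie over $\Sigma$. By the
argument principle on small circles, $\sigma_n$ then meets $\Gamma$ at a point
$w_n\to w_0$. In both cases, $\mu(\sigma_n)(\{w_n\})\le\mu(\sigma)(\{w_0\})$. Let
$\Delta_n$ be the disc of radius $r$ around $w_n$. Corollary~\ref{cor:disc} gives
\[
	\limsup_{n\to\infty}\mu(\sigma_n)(\Delta_n)\le\mu(\sigma)(\{w_0\})+\varepsilon M
	+C_\varepsilon(r^2+\ell_r),
\]
where $\ell_r$ is the length of $\sigma$ along $|w-w_0|=r$. The positive part of
$\mu(\sigma_n)$ has mass at most $M$, so that
\[
	\int_{\Delta_n}\chi\,\mu(\sigma_n)\le
	\Bigl(\inf_{\Delta_n}\chi\Bigr)\mu(\sigma_n)(\Delta_n)+CMr.
\]
Letting first $r\to0$ and then $\varepsilon\to0$, we obtain \eqref{eq:usc}.

If $\sigma\subset\Gamma'$, the same argument for $\mu'$, with $w_n=w_0$ throughout,
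shows that $\limsup\int\chi\,\mu'(\sigma_n)\le\int\chi\,\sigma^*\kappa'=0$. We
conclude because $\mu^\sharp\le\mu'$.
\end{proof}

\section{Invariant measures}

\subsection{Mean values}

We give $\cS$ the topology of locally uniform convergence, and write
$\sigma_\lambda=\sigma(\cdot+\lambda)$ for $\lambda\in\Lambda$. Let $P$ be an ergodic
invariant probability measure on $\cS$. Let $\beta(\sigma)$ be a positive measure on
$\CC$ that depends measurably and equivariantly on $\sigma$. Then
$\langle\beta\rangle$ is also the expectation of $\int\chi\,\beta(\sigma)$. The
pointwise ergodic theorem for dilates of rectangles \cite[\S6.2]{Kre} shows that, for
almost every $\sigma$,
\begin{equation}\label{eq:ergodic}
	\lim_{R\to\infty}R^{-2}\int\theta(w/R)\,\beta(\sigma)
	=\langle\beta\rangle\int\theta\,\omega_E
\end{equation}
for all continuous $\theta\ge0$ with compact support. We say that the \emph{rescaled
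measures} converge to $\langle\beta\rangle\omega_E$.

If $P$ is carried by admissible sections and $\langle\sigma^*\omega\rangle<\infty$, we
put
\[
	e(P)=\langle n_1(\sigma)\rangle-2\langle\sigma^*\FS\rangle.
\]

\begin{lemma}\label{lem:mean}
In this situation, $\langle\mu\rangle=e(P)$; in particular,
$e(P)\le\langle\sigma^*\omega\rangle$. If $P$ is carried by sections not contained in
$\Gamma'$, and $\langle\sigma^*\omega'\rangle<\infty$, then also
$\langle\mu^\sharp\rangle=e(P)$.
\end{lemma}

\begin{proof}
The functions $U_R(w)=R^{-2}\log H(\sigma)(Rw)$ are bounded below for $R\ge1$, and
$dd^cU_R$ is bounded above by the rescaled measure of $3\sigma^*\omega$. Since $P$ is
invariant, $U_R$ tends to zero in measure on the product of $\cS$ and any disc. Along
a subsequence, it therefore tends to zero locally in measure for almost every
$\sigma$, and then $dd^cU_R\to0$ by Lemma~\ref{lem:compact}. Now
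\[
	dd^c\log H(\sigma)=(\sigma^*\kappa+2\sigma^*\FS)-\sum k(w)\delta_w.
\]
By \eqref{eq:ergodic}, the two terms on the right have the same finite mean. This
proves the first assertion; the second follows from the same argument for $H'$.
\end{proof}

\subsection{The gap theorem}

Let $Q$ be a bounded open parallelogram, and $\sigma$ an admissible section. The
\emph{type} of $\sigma$ on $Q$ is the finite list of points $w\in Q$ with $k_1(w)>0$.
Each point is labeled by $k(w)$ and by whether it lies over $\Sigma$; if it does, we
also record which branches of $\Gamma$ realize the order $k(w)$. We say that a sequence
of types converges if the labels are eventually constant and the points converge. In
this way, the type is a Borel map to a separable metric space.

\begin{lemma}\label{lem:zeros}
Suppose that $\sigma_n\neq\tau_n$ both converge in $\cS$ to an admissible section
$\sigma$, and that their types on $Q$ converge to that of $\sigma$. Then for large
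$n$, the equation $\sigma_n=\tau_n$ has at least $n_1(\sigma)(Q)$ solutions in $Q$,
counted with multiplicity.
\end{lemma}

\begin{proof}
Let $w_0$ be a point in the type of $\sigma$, and $k=k(w_0)$. If $w_0$ lies over
$\Sigma$, then $\sigma_n$ and $\tau_n$ have contact of order $k$ with the same branch
at $w_0$. So they have contact of order at least $k$ with each other.

Otherwise, choose a fiber coordinate near $w_0$ in which the relevant branch is zero.
On a small disc, each of $\sigma_n$ and $\tau_n$ has a single zero, of order $k$. Thus
$\sigma_n=y_n^k$ and $\tau_n=\tilde y_n^k$, where $y_n$ and $\tilde y_n$ converge to
the same function with a simple zero at $w_0$. For each $k$-th root of unity
$\zeta\ne1$, the factor $y_n-\zeta\tilde y_n$ of $\sigma_n-\tau_n$ has a zero near
$w_0$. This gives $k-1$ solutions.
\end{proof}

For a periodic admissible section $\tau$, we write $e(\tau)$ and
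$\langle\tau^*\omega\rangle$ for the values given by the uniform measure on its orbit.

\begin{corollary}\label{cor:countable}
Only countably many periodic admissible sections have $e(\tau)>0$.
\end{corollary}

\begin{proof}
Otherwise, uncountably many share a period lattice $\Lambda_0\subset\Lambda$, a degree
$d$ on $\CC/\Lambda_0$, and an open period parallelogram $Q$ for $\Lambda_0$ with
$n_1(\tau)(Q)>2d$. By separability, one of them is a limit of others, with convergence
of types. This contradicts Lemma~\ref{lem:zeros}, since two distinct maps of degree
$d$ to $\PP^1$ agree at exactly $2d$ points, counted with multiplicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
An ergodic measure with an atom is carried by a finite orbit, so assume that $P$ has
no atoms. Put $a=\langle\sigma^*\FS\rangle$. Choose an open period parallelogram $Q$
whose boundary almost surely carries no mass of $n_1$, and put
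$M(\sigma)=n_1(\sigma)(Q)$. By Lusin's theorem, there are constants $N,c>0$, and a
compact set $\cK$ of admissible sections on which the type is continuous, such that
\begin{equation}\label{eq:K}
	\int\min(M,N)\,dP-2N\cdot P(\cS\setminus\cK)\ge2a+c.
\end{equation}

There is then a constant $\varepsilon_0>0$ with the following property:
\begin{itemize}
\item[$(*)$] If $\sigma\ne\tau$ belong to $\cK$, and $[\sigma,\tau]\le\varepsilon_0$ on
at least half of $Q$, then $\sigma=\tau$ has at least $M(\sigma)$ solutions in $Q$.
\end{itemize}
Indeed, a sequence of counterexamples with $\varepsilon_0\to0$ would subconverge to a
pair of sections that agree on a set of positive measure. These are equal, and we get
a contradiction with Lemma~\ref{lem:zeros}.

Now consider the three equivariant measures
\[
	\sigma^*\FS,\qquad\sum_\lambda\min\bigl(M(\sigma_\lambda),N\bigr)\delta_\lambda,
	\qquad\sum_{\sigma_\lambda\notin\cK}\delta_\lambda.
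\]
By Egorov's theorem, there is a compact set of positive measure on which their
rescaled measures converge uniformly, as $R\to\infty$ through the integers. This set
is infinite, so it contains sequences $\sigma_n\ne\tau_n$ with a common limit. The
functions $U_n=-\log[\sigma_n,\tau_n]^2\ge0$ tend to infinity locally uniformly, and
\[
	dd^cU_n=\sigma_n^*\FS+\tau_n^*\FS-\zeta_n,
\]
where $\zeta_n$ counts the solutions of $\sigma_n=\tau_n$.

By Jensen's formula and \eqref{eq:ergodic}, there is a constant $K>0$ such that, for
each $n$, the mean of $U_n$ over $|w|<R$ is at most $KR^2$ when $R$ is large. Let
$R_n$ be the least positive integer for which this bound holds. Then $R_n\to\infty$.
By Lemma~\ref{lem:compact}, a subsequence of $R_n^{-2}U_n(R_nw)$ converges in
$L^1_{\mathrm{loc}}(\CC)$ to a function $V\ge0$ with
\begin{equation}\label{eq:V1}
	dd^cV\le2a\,\omega_E.
\end{equation}
The bound fails at $R_n-1$, so the mean of $V$ over the unit disc is $K$. By
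\eqref{eq:V1}, we may choose the representative of $V$ for which $V-C|w|^2$ is
superharmonic. Then $\Omega=\{V>0\}$ is open and nonempty.

Fix a compact set in $\Omega$, and consider the cells $Q+\lambda$ that meet its dilate
by $R_n$. For all but $o(R_n^2)$ of them, we have
$[\sigma_n,\tau_n]\le\varepsilon_0$ on at least half of the cell. For such a cell,
$(*)$ shows that
\[
	\zeta_n(Q+\lambda)\ge\min\bigl(M(\sigma_{n,\lambda}),N\bigr)
	-N\cdot1_{\sigma_{n,\lambda}\notin\cK}-N\cdot1_{\tau_{n,\lambda}\notin\cK}.
\]
Rescaling, and using uniform convergence and \eqref{eq:K}, we find that
$dd^cV\le-c\,\omega_E$ on $\Omega$. By the minimum principle, there is a constant
$c'>0$ such that
\begin{equation}\label{eq:V2}
	V(w)\ge c'\bigl(R^2-|w-w_1|^2\bigr)
\end{equation}
on every disc $|w-w_1|<R$ contained in $\Omega$.

If $\Omega=\CC$, this forces $V\equiv\infty$, which is absurd. Otherwise, some disc in
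$\Omega$ has a boundary point $w_0$ with $V(w_0)=0$. By \eqref{eq:V2}, the mean of $V$
over a small circle $|w-w_0|=r$ is at least a positive multiple of $r$. By
\eqref{eq:V1}, it is at most $Cr^2$. This contradiction proves the theorem.
\end{proof}

\subsection{Exceptional sections}

We now construct invariant measures as limits. Let $\mathcal M$ be the Polish space of
measurable maps $\CC\to\PP^1$, with local convergence in measure. It contains $\cS$ as
a Borel subset, with the same Borel structure. A section over a smaller domain is
extended by a constant.

\begin{lemma}\label{lem:limit}
Let $\xi_n$ be random sections, not contained in $\Gamma'$, over discs $|w|<r_n$ with
$r_n\to\infty$. Assume that, for each $\lambda\in\Lambda$, the laws of $\xi_n$ and
$\xi_{n,\lambda}$ differ by $o(1)$ in total variation, and
\[
	\limsup_n\mathbf E\int_{\Pi+\lambda}\xi_n^*\omega'<\infty.
\]
Then the laws of the $\xi_n$ have a convergent subsequence. The limit $P$ of any such
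subsequence is an invariant measure on $\cS$ with
$\langle\sigma^*\omega'\rangle<\infty$, and $\int F\,dP\ge\limsup\mathbf EF(\xi_n)$
along that subsequence.
\end{lemma}

\begin{proof}
On a fixed disc, sections with a given bound on their area form a relatively compact
set for convergence in measure. So the laws are tight, by Markov's inequality. Any
limit is clearly invariant. By Skorokhod's theorem, we may assume that $\xi_n\to\xi$
almost surely. Fatou's lemma and Montel's theorem show that $\xi\in\cS$ almost surely,
with finite expected area. The last assertion follows from Fatou's lemma and
Proposition~\ref{prop:F}.
\end{proof}

By Lemma~\ref{lem:mean}, almost every ergodic component $P_0$ of such a measure is of
one of two kinds. Either $P_0$ is carried by sections contained in $\Gamma'$, and
$\int F\,dP_0<0$; or else
\begin{equation}\label{eq:components}
	\int F\,dP_0<e(P_0)-\eta\langle\sigma^*\omega\rangle.
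\end{equation}
In the second case, Theorem~\ref{thm:gap} says that $e(P_0)\le0$ unless $P_0$ is
carried by a finite orbit.

\begin{definition}
For $\eta>0$, a periodic admissible section $\tau$ is \emph{$\eta$-exceptional} if
$e(\tau)\ge\eta\langle\tau^*\omega\rangle$.
\end{definition}

\begin{proposition}\label{prop:finite}
For each $\eta_0>0$, there are only finitely many $\eta_0$-exceptional sections.
\end{proposition}

\begin{proof}
Suppose that $\tau_1,\tau_2,\dotsc$ are $\eta_0$-exceptional, with distinct orbits,
and let $P_n$ be the uniform measure on the orbit of $\tau_n$. In this proof we use
$F$ with $\eta=0$. Proposition~\ref{prop:F}(a), for $\ba'=\ba$ and $\delta=\eta_0/16$,
gives $e(\tau_n)\le C+\frac12\eta_0\langle\tau_n^*\omega\rangle$. Hence
$\langle\tau_n^*\omega\rangle$ is bounded. By Lemma~\ref{lem:limit}, we may assume
that $P_n\to P$, with $\langle\sigma^*\omega\rangle<\infty$ for $P$.

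The sum of $P(\{\tau\})e(\tau)$ over the countably many sections in
Corollary~\ref{cor:countable} converges, because
$e(\tau)\le\langle\tau^*\omega\rangle$. Choose $\ba'$ so that those not contained in
$\Gamma'$ contribute at most $\eta_0/2$. With this choice, \eqref{eq:components} gives
$\int F\,dP\le\eta_0/2$ for every $\delta>0$.

On the other hand, $\Gamma'$ contains only finitely many sections, so
$\tau_n\not\subset\Gamma'$ for large $n$. The means $\langle\tau_n^*\omega'\rangle$
are bounded, by \eqref{eq:heights} for $\ba'$. Since
$\langle\tau_n^*\omega\rangle\ge1$, we get
\[
	\int F\,dP_n=e(\tau_n)-16\delta\langle\tau_n^*\omega'\rangle\ge\eta_0-C\delta,
\]
with $C$ independent of $\delta$. For small $\delta$, this contradicts
Lemma~\ref{lem:limit}.
\end{proof}

For an integer $L\ge1$, let $I_L=\{0,\dotsc,L-1\}^2\subset\Lambda$. Put
$\chi_L=\sum_{\lambda\in I_L}\chi(\cdot-\lambda)$ and $W_L=\Pi+I_L$, which is an open
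parallelogram of side $L+3$.

\begin{proposition}\label{prop:block}
Let $\eta,\delta>0$, and suppose that $\Gamma'$ contains every $\eta$-exceptional
section. Then for all sufficiently large $L$, every section $\sigma$ over $W_L$ that
is not contained in $\Gamma'$ satisfies
\[
	\int\chi_L\bigl(\mu^\sharp(\sigma)-\eta\,\sigma^*\omega\bigr)
	\le16\delta\int_{W_L}\sigma^*\omega'.
\]
\end{proposition}

\begin{proof}
A point lies in at most $16$ translates of $\Pi$, so it is enough to prove that
$\sum_{\lambda\in I_L}F(\sigma_\lambda)\le0$. Suppose that this fails for sections
$\sigma_n$ over $W_{L_n}$, with $L_n\to\infty$. By Proposition~\ref{prop:F}(a), the
$\omega'$-area of $\sigma_n$ is $O(L_n^2)$.

Let $\xi_n=\sigma_{n,\lambda}$, where $\lambda$ is chosen uniformly among the points of
$I_{L_n}$ at distance at least $\sqrt{L_n}$ from $\partial W_{L_n}$. The points left
out form a proportion $o(1)$, and $F$ is bounded above; hence $\liminf\mathbf
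EF(\xi_n)\ge0$. Lemma~\ref{lem:limit} now produces an invariant measure with $\int
F\,dP\ge0$. But by \eqref{eq:components}, Theorem~\ref{thm:gap}, and the assumption on
$\Gamma'$, the integral of $F$ is negative on almost every ergodic component.
\end{proof}

\section{The second main theorem}

\subsection{The case of moving targets}

To pass from sections to arbitrary curves, we use the following consequence of
Ahlfors' covering theorems \cite{Ahl}. Let $W$ be a Jordan domain with piecewise
analytic boundary in an elliptic curve. Consider a nonconstant holomorphic map from a
closed disc to that curve, with mean sheet number $s_0$ and boundary length $\ell$.
Then there are at least $s_0-h\ell$ islands over $W$, and the sum of their degrees is
at most $s_0+h\ell$, where $h$ does not depend on the map. It follows that the number
$p$ of islands of degree one satisfies $|p-s_0|\le3h\ell$.

\begin{proof}[Proof of Theorem~\ref{thm:targets}]
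We first choose $\eta>0$ small. By Proposition~\ref{prop:finite}, there is a system
$\ba'$ such that $\Gamma'$ contains all $\eta$-exceptional sections. We then choose
$\delta>0$ small, and finally $L$ large. Constants written $C$ may depend on $\eta$
and $\delta$, but not on $L$ or $\varphi$.

The closure of $W_L$ embeds into $E_L=\CC/(L+4)\Lambda$. In case (a), $g$ lifts to
$E_L$; we let $R$ be the disc $|z|<t$, for general $t$, and put
$\beta=1+\ell'(\partial R)$. In case (b), we may assume that $g$ lifts, because an
unramified cover of $Y$ multiplies every term by its degree; we put $R=Y$ and
$\beta=2\gamma-2$. Write
\[
	A_E=\int_Rg^*\omega_E,\qquad A'=\int_R\varphi^*\omega',\qquad
	n=\#\bigl(R\cap g^{-1}\Sigma'\bigr),
\]
so that $A_E\le A'$. Let $p$ be the number of islands of degree one over $W_L$. Then
\begin{equation}\label{eq:islands}
	\bigl|p-(L+4)^{-2}A_E\bigr|\le C_L\beta.
\end{equation}
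This is Ahlfors' theorem in case (a), and the Riemann--Hurwitz formula in case (b).

Define $\Theta$ to be $\chi_L\circ g$ on these islands, and zero elsewhere. On each
island, $\varphi$ is a section over $W_L$, so Proposition~\ref{prop:block} gives
\begin{equation}\label{eq:inside}
	\int_R\Theta\,\mu^\sharp(\varphi)\le\eta\int_R\varphi^*\omega+16\delta A'.
\end{equation}

For $0<s<1$, the region $R\setminus\{\Theta\ge s\}$ is obtained from $R$ by removing
$p$ closed discs, and so has $\rho^+\le p+\beta$. Apply Proposition~\ref{prop:Y} for
$\ba'$ to these regions and integrate over $s$. The result is
\[
	\int_R(1-\Theta)\,\mu'(\varphi)\le\delta A'+C\Bigl(\int_R(1-\Theta)g^*\omega_E
	+\sum_{R\cap g^{-1}\Sigma'}(1-\Theta)+p+\beta+\int_0^1\ell'(\Theta=s)\,ds\Bigr).
\]
We estimate the terms in parentheses using \eqref{eq:islands}. The first equals
$A_E-pL^2$, which is at most $8A_E/L+C_L\beta$. The second equals
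\[
	n-pL^2\#\Sigma'=(n-A_E\,\#\Sigma')+(A_E-pL^2)\,\#\Sigma'.
\]
The third is at most $A_E/L^2+C_L\beta$. The Dirichlet integral of $\Theta$ is at most
$CpL$, by conformal invariance. So by the coarea formula and the Cauchy--Schwarz
inequality, the last term is at most
\[
	L^{-1/2}A'+CpL^{3/2}\le CL^{-1/2}A'+C_L\beta.
\]
Now add \eqref{eq:inside}, and recall that $\mu^\sharp\le\mu'$. For $L$ large, we
arrive at
\begin{equation}\label{eq:unintegrated}
	\mu^\sharp(\varphi)(R)\le\eta\int_R\varphi^*\omega+18\delta A'
	+C(n-A_E\,\#\Sigma')+C_L\beta.
\end{equation}

In case (b), the left side is $n_1(\varphi)(Y)-2\deg x$, and $n\le A_E\,\#\Sigma'$.
The assertion follows from \eqref{eq:heights} for $\ba$ and $\ba'$, given the order in
which $\eta$ and $\delta$ were chosen.

In case (a), integrate \eqref{eq:unintegrated} against $dt/t$ from $1$ to $r$. By
Jensen's formula and \eqref{eq:H}, the left side gives at least
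\[
	m(r,\ba)+N_1(r,\ba)-2T(r,x)-O(1).
\]
The integral of $n-A_E\,\#\Sigma'$ is bounded above, by the first main theorem for
$g$. Put $T=T(r,\omega')$. The length--area inequality $\ell'^{\,2}\le Ct\,dA'/dt$ and
the Cauchy--Schwarz inequality give
\[
	\int_1^r\ell'\,\frac{dt}t\le C\Bigl(T\log\frac{A'(r)}{A'(1)}\Bigr)^{1/2}.
\]
Outside a set of finite measure, $A'(r)=r\,dT/dr\le rT^2$. Also, $T\ge T(r,g)$ grows
at least like $r^2$. The integral of $\beta$ is therefore $o(T)$ outside that set, and
we again conclude from \eqref{eq:heights}.
\end{proof}

\subsection{Proofs for surfaces}\label{subsec:surfaces}

Let $f\colon S\to E$ be surjective. Choose a rational function $x$ on $S$ such that
$\pi=(x,f)$ is generically finite over $\PP^1\times E$. We may assume that $\pi$ is a
morphism. Indeed, blowing up a point and replacing $D$ by its reduced preimage adds an
effective divisor to the pullback of $K_S+D$, and does not change $\varphi^{-1}(D)$.
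Let $J$ be the sum of $D$ and the ramification divisor of $\pi$, so that
\begin{equation}\label{eq:J}
	\mathcal O_S(J)\simeq\mathcal O_S(K_S+D)\otimes x^*\mathcal O(2).
\end{equation}

Choose a finite set $\mathcal Y$ of nonzero rational functions such that, near any
point, $\Omega_S^1(\log D)$ has a basis $\dlog y,\dlog y'$ with $y,y'\in\mathcal Y$.
For a system of targets, let $S^\circ\subset S$ be the complement of
$\pi^{-1}\Gamma\cup f^{-1}\Sigma$. We take $\Gamma$ and $\Sigma$ so large that:
\begin{enumerate}
\item over $E\setminus\Sigma$, the morphism $f$ is smooth and $\pi$ is finite;
\item $\pi$ is \'etale on $S^\circ$;
\item $S^\circ$ is disjoint from $D$, and every $y\in\mathcal Y$ is a unit on it.
\end{enumerate}

\begin{lemma}\label{lem:forms}
Put $|\Omega|=|dx\wedge dw|/(1+|x|^2)$. For $y,y'\in\mathcal Y$, one has on $S^\circ$
\[
	|\dlog y\wedge dw|\le CH^{1/2}|\Omega|,\qquad
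	|\dlog y\wedge\dlog y'|\le\frac{CH^{1/2}}{\dist(w,\Sigma)}|\Omega|.
\]
\end{lemma}

\begin{proof}
On the minimal resolution of $\cX$, the marked sections and the fibers over $\Sigma$
form a normal crossing divisor. Let $\vartheta$ be a local generator of the one-forms
on $B$ with logarithmic poles over $\Sigma$; its size is comparable to
$|dw|/\dist(w,\Sigma)$. The family is semistable, so the logarithmic two-forms are
generated by the $\alpha_{ij}\wedge\vartheta$. Moreover,
$\sum|\alpha_{ij}\wedge dw|^2=H|\Omega|^2$.

Each $y\in\mathcal Y$ is an algebraic function with no zeros, poles, or branching
outside the boundary divisor. Locally, after extracting roots of the coordinates, it
is a monomial times a unit. Hence $\dlog y$ has bounded coefficients in a logarithmic
frame, and so does $\vartheta$. Both inequalities follow.
\end{proof}

The second inequality says that a Weil function $\lambda_J$ for $J$ satisfies
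\begin{equation}\label{eq:weil}
	\lambda_J\le\max_i\log\frac1{[x,a_i]}+\log\frac1{\dist(w,\Sigma)}+O(1).
\end{equation}

\begin{lemma}\label{lem:orders}
Let $\varphi\colon Y\to S$ be a holomorphic map that meets $S^\circ$, with
$g=f\circ\varphi$ nonconstant. Let $k_1$ be the function attached to the curve
$\pi\circ\varphi$. Then, at every point $z\in Y$,
\[
	\ord_z\varphi^*J\le1_{\varphi(z)\in D}+k_1(z)+2\ord_zdg.
\]
\end{lemma}

\begin{proof}
Suppose that $g(z)\notin\Sigma$. There is nothing to prove unless
$\pi(\varphi(z))\in\Gamma$. In suitable coordinates, $\pi$ then has the form
$(t,w)\mapsto(t^e,w)$, with $\Gamma$ the image of $t=0$. Let $j\ge1$ be the order of
$t\circ\varphi$, so that $k_1(z)=ej-1$. The left side is $ej$ if $\varphi(z)\in D$,
and $(e-1)j$ otherwise. The inequality holds in both cases.

Suppose that $g(z)\in\Sigma$. Then \eqref{eq:weil} gives $\ord_z\varphi^*J\le
k_1(z)+1+\ord_zdg$. This is enough unless $\varphi(z)\notin D$ and $dg(z)\ne0$. In
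that case, $f$ is a submersion at $\varphi(z)$, so some $\dlog y\wedge dw$ generates
$K_S$ there. The first inequality of Lemma~\ref{lem:forms} now gives
$\ord_z\varphi^*J\le k_1(z)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:algebraic}]
Apply Theorem~\ref{thm:targets} with a small $\varepsilon_1>0$, and put
$Z_\varepsilon=\pi^{-1}\Gamma'\cup f^{-1}\Sigma$. Let $\varphi$ be nonconstant, with
image not contained in $Z_\varepsilon$.

If $g=f\circ\varphi$ is constant, then $\varphi$ maps to a smooth fiber that is
transverse to $D$. Both assertions follow from adjunction, together with the second
main theorem for curves or the Riemann--Hurwitz formula.

Now let $g$ be nonconstant, and $Y=\CC$. By \eqref{eq:J}, \eqref{eq:weil}, and
Lemma~\ref{lem:orders},
\begin{align*}
	T(r,K_S+D)+2T(r,x)&=m(r,J)+N(r,J)+O(1)\\
	&\le\bar N(r,D)+m(r,\ba)+N_1(r,\ba)\\
	&\qquad+m_g(r,\Sigma)+2N_{\mathrm{ram}\,g}(r)+O(1).
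\end{align*}
The second main theorem for the elliptic curve $E$ shows that the last line is
$o(T(r,g))$ outside a set of finite measure. Theorem~\ref{thm:targets}(a) therefore
gives
\[
	T(r,K_S+D)\le\bar N(r,D)+2\varepsilon_1\bigl(T(r,x)+T(r,g)\bigr)\exc.
\]
Since $A$ is ample, $T(r,x)+T(r,g)\le C\,T(r,A)+O(1)$, with $C$ independent of
$\varphi$ and $\varepsilon_1$. This proves \eqref{eq:SMT}.

For compact $Y$, summing Lemma~\ref{lem:orders} over all points gives
\[
	\deg\varphi^*(K_S+D)+2\deg x\le\#\varphi^{-1}(D)+n_1(\pi\circ\varphi)(Y)+2(2\gamma-2),
\]
and we conclude in the same way from Theorem~\ref{thm:targets}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irregular}]
If the Albanese image of $S$ is a surface, this is Yamanoi's theorem \cite{Y2,Y3}.
Otherwise, $S$ maps onto a curve of positive genus. That curve is elliptic if $S$
carries a Zariski dense entire curve, and so Theorem~\ref{thm:main} applies.
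\end{proof}

\end{document}
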